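# Exponential Formation of Shock-Induced Solitary Waves in Granular Crystals

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

A shock applied to an uncompressed chain of identical spheres is observed to settle into a solitary wave (SW) after a short transition regime. Existing descriptions of this regime rest on approximations and simulations. We prove that a SW forms, for the exact discrete Hertz equations, under every finite duration load that is sufficiently close to the force pulse of a SW. The load may also have a low, slowly decaying tail of arbitrarily large duration and momentum. The peak contact forces converge geometrically along the chain, with an explicit rate. The number of granules in the transition regime is therefore at most logarithmic in the required accuracy, uniformly in the duration of the load. The main step is a proof that the Hertzian SW is spectrally and asymptotically stable. No continuum limit or numerical computation is used.

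## 1. Introduction

Nesterenko [1] found that an uncompressed chain of elastic spheres carries strongly localized SWs. Their existence in the discrete chain follows from the theorem of Friesecke and Wattis [2,3]. English and Pego [4] proved that they decay doubly exponentially, and Stefanov and Kevrekidis [5] constructed bell-shaped profiles. Their emergence from impacts has been studied numerically and experimentally [6,7].

For shocks of finite duration, Hasan and Nemat-Nasser [8,9] estimated the amplitude of the primary SW, the peak contact forces that precede it, and the number $p$ of granules in the transition regime. For a long shock of duration $T$, their estimate is $p\simeq 5+(T-\hat T)V_{SW}/2R$. Here $V_{SW}$ is the wave speed, $R$ is the granule radius, and $\hat T$ is the duration at which the shock carries the momentum of one SW of the same peak force. These formulas assume that a SW forms, and they are checked against simulations.

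To justify that assumption one needs stability of the SW. For lattices, asymptotic stability has been proved near the Korteweg–de Vries (KdV) limit [10], for the integrable Toda lattice [11], and in a high-energy limit for singular potentials [12]. The problem between these limits is described as open in [12]. The uncompressed Hertz chain belongs to none of these cases, since its SWs have the same shape at every amplitude. For Hertz-type contacts, linear stability is known in a continuum model for contact exponents near 1 [13]. The energy criterion of [14] locates changes of stability but does not exclude unstable modes. To our knowledge, neither stability nor formation has been proved for the physical exponent $3/2$.

Here we prove both. We use the exponentially weighted spaces and modulation strategy of Friesecke and Pego [10]. The idea of removing neutral modes by a transformation follows Mizumachi and Pego [11], and the use of log-concavity was suggested by the virial identity of Martel and Merle for generalized KdV equations [15]. The new ingredients are a lattice transformation that needs no integrability, a Lyapunov functional for the transformed system, and a quantitative log-concavity bound for the SW.

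## 2. System under Consideration

Consider a semi-infinite chain of touching spheres of mass $m_g$, initially at rest. The Hertz constant is $k_H=E\sqrt{2R}/[3(1-\nu^2)]$, with Young's modulus $E$ and Poisson's ratio $\nu$. Choose any unit of force $F_*$, and measure length in $(F_*/k_H)^{2/3}$ and time in $m_g^{1/2}k_H^{-1/3}F_*^{-1/6}$. With displacements $u_i$, overlaps $\delta_i=u_{i-1}-u_i$ and velocities $v_i$, the motion obeys

$$\dot v_i=F_i-F_{i+1}\quad(i\ge1);\qquad \dot\delta_i=v_{i-1}-v_i,\quad F_i=(\delta_i)_+^{3/2}\quad(i\ge2);\qquad F_1=f(t).\tag{1}$$

The energy $H=\sum\frac12v_i^2+\sum\frac25(\delta_i)_+^{5/2}$ satisfies $\dot H=fv_1$.

Let $\chi$ be the indicator function of $[-\frac12,\frac12]$, and let $\Lambda=\chi*\chi=(1-|t|)_+$. A SW of unit speed in the doubly infinite chain is determined by

$$\varphi=\Lambda*G,\qquad G=\varphi^{3/2},\qquad V=\chi*G,\tag{2}$$

where $\varphi$, $G$ and $V$ are its overlap, force and velocity profiles. We fix the even, log-concave solution constructed in Lemma 1 and denote its energy by $H_0$. Set

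$$\Psi(c,\tau)=\big(c^4\varphi(\tau-i),\;c^5V(\tau-i-\tfrac12)\big)_{i\in\mathbb Z},\qquad \Phi^{c,\theta}(t)=\Psi(c,ct-\theta).$$

The SW $\Phi^{c,\theta}$ has speed $c$, peak force $c^6G(0)$ and energy $c^{10}H_0$.

We consider integrable loads of finite duration of the form

$$f(t)=G(t-1)+g(t)+q(t).\tag{3}$$

The distortion $g$ is arbitrary and includes the truncation of the pulse. The tail $q$ vanishes for $t<0$ and is nonnegative and nonincreasing for $t\ge0$. Their combined size is

$$\varepsilon=\int_{\mathbb R}(1+e^{-t})|g|\,dt+q(0)+\int_0^\infty(1+t)^{-2/5}q\,dt.\tag{4}$$

Since $F_*$ is arbitrary, all shock intensities are included.

## 3. Problem Statement

Let $F_{i_{max}}=\sup_tF_i(t)$. We ask (i) whether the response converges to a SW, with some peak force $F_{SW_{max}}$, and (ii) how fast $F_{i_{max}}$ approaches this value. For a tolerance $\beta>0$, we define the length $p(\beta)$ of the transition regime as the least integer $p\ge2$ such that

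$$\left|F_{i_{max}}/F_{SW_{max}}-1\right|\le\beta\qquad\text{for all }i\ge p.$$

States $x=(\delta_i,v_i)_{i\in\mathbb Z}$ are measured in the space $X$ with norm

$$\|x\|^2=\sum_i e^{2i}\big(|\delta_i|^2+|v_i|^2\big).$$

Components absent from (1) are set to zero, and $\Pi$ is the projection onto those present. The shift $(\mathsf Sx)_i=x_{i+1}$ satisfies $\|\mathsf Sx\|=e^{-1}\|x\|$.

## 4. Analytical Results

### 4.1. Number of granules and peak contact forces in the transition regime

**Theorem 1.** *Let $0<\gamma<1/20$. There are $\varepsilon_0,C>0$ with the following property. For every load (3) with $\varepsilon\le\varepsilon_0$, there are $c,\theta$ with $|c-1|+|\theta|\le C\varepsilon$ such that*

$$e^{-ct}\,\|x(t)-\Pi\Phi^{c,\theta}(t)\|\le C\varepsilon e^{-\gamma ct},\qquad t\ge0.\tag{5}$$

*With $F_{SW_{max}}=c^6G(0)$,*

$$\left|\frac{F_{i_{max}}}{F_{SW_{max}}}-1\right|\le C\varepsilon e^{-\gamma i}\quad(i\ge2),\qquad p(\beta)\le2+\frac1\gamma\ln_+\frac{C\varepsilon}{\beta}.\tag{6}$$

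*If $q=0$, the total work $\mathcal W=\int fv_1\,dt$ determines the amplitude to second order:*

$$1-C\varepsilon^2\le\frac{F_{SW_{max}}}{G(0)\,(\mathcal W/H_0)^{3/5}}\le1.\tag{7}$$

The constants do not depend on the duration or momentum of the load. For example, a tail of height $T^{-4/5}$ and duration $T$ contributes $O(T^{-1/5})$ to $\varepsilon$, while it carries momentum $T^{1/5}$. Thus $p(\beta)$ can stay bounded as the duration and momentum tend to infinity, and the linear growth estimated in [9] does not extend to all slowly decaying loads.

### 4.2. Stability of the SW

**Theorem 2.** *In the unforced doubly infinite chain, let $x(0)=\Psi(1,0)+y$, with $\varepsilon=\|y\|+\|y\|_{\ell^2}\le\varepsilon_0$. Then (5) holds with $\Pi$ omitted, for some $c,\theta$ with $|c-1|+|\theta|\le C\varepsilon$.*

Both theorems follow from a linear result. Write $\varphi_i=\varphi(t-i)$, $G_i=G(t-i)$, $V_i=V(t-i-\frac12)$, $m_i=\varphi_i^{1/2}$ and $a_i=\frac32m_i$. A perturbation $y=(\eta_i,\xi_i)$ of $\Phi^{1,0}$ obeys, to first order,

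$$\dot\eta_i=\xi_{i-1}-\xi_i,\qquad\dot\xi_i=a_i\eta_i-a_{i+1}\eta_{i+1}.\tag{8}$$

Let $M:y(0)\mapsto\mathsf Sy(1)$ be the map that advances (8) by one granule. The translation and scaling modes, $y^T=\partial_\tau\Psi(1,0)$ and $y^S=\partial_c\Psi(1,0)$, satisfy $My^T=y^T$ and $My^S=y^S+y^T$.

**Theorem 3.** *There is a closed $M$-invariant subspace $Z$ such that $X=\mathrm{span}\{y^T,y^S\}\oplus Z$, and the spectral radius of $M|_Z$ is at most $e^{-1/20}$.*

## 5. Analytical Validation

We first bound the shape of the SW, then prove Theorem 3, and finally return to the loaded chain.

### 5.1. Shape of a SW

Call a function $\kappa$-log-concave if its product with $e^{\kappa t^2/2}$ is log-concave. We use two standard facts.

**(A)** Convolution preserves log-concavity. The convolution of a $\kappa_1$-log-concave and a $\kappa_2$-log-concave function is $(\kappa_1^{-1}+\kappa_2^{-1})^{-1}$-log-concave [16].

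**(B)** A probability density proportional to $\chi$ times a log-concave function has variance at most $1/12$. With $\Lambda$ in place of $\chi$, the bound is $1/6$.

To see (B), compare with the density proportional to $\chi e^{bs}$, or $\Lambda e^{bs}$, that has the same mean. The given density exceeds it exactly on an interval, with endpoints $s_1,s_2$. Integrating the difference against $(s-s_1)(s-s_2)$ shows that the given variance is the smaller one. The comparison variance is $b^{-2}-[2\sinh(b/2)]^{-2}\le1/12$, or twice this value.

**Lemma 1.** *Equation (2) has a smooth, positive, even solution with $G$ $\frac12$-log-concave.*

*Proof.* We use the iteration of [4], with a monotonicity argument of the kind used in [17]. Start from $G^{(0)}\propto e^{-t^2/4}$ with unit $L^{5/3}$ norm, and put

$$G^{(j+1)}=(\Lambda*G^{(j)}/\lambda_j)^{3/2},\qquad\lambda_j=\|\Lambda*G^{(j)}\|_{5/2}.$$

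All iterates are even and have unit $L^{5/3}$ norm. Since $\Lambda$ is 1-log-concave, (A) shows that they are all $\frac12$-log-concave.

Let $N_j=\|\chi*G^{(j)}\|_2^2$. We have $\lambda_j=\int(\chi*G^{(j)})(\chi*G^{(j+1)})$, so the Hölder and Cauchy–Schwarz inequalities give $N_j\le\lambda_j\le\sqrt{N_jN_{j+1}}$. Young's inequality bounds $\lambda_j$. Hence $N_j$ increases to a limit, and

$$\|\chi*(G^{(j+1)}-G^{(j)})\|_2^2\le N_{j+1}-N_j\to0.$$

The iterates are uniformly Lipschitz and bounded by $Ce^{-t^2/4}$. A subsequence therefore converges in every $L^p$, and its limit $G^\infty$ is a fixed point because convolution with $\chi$ is injective on $L^2$. With $\lambda=\lim\lambda_j$, the function $G=\lambda^{-3}G^\infty$ solves (2). Positivity and then smoothness follow from (2). ∎

**Lemma 2.** *(a) $\varphi^{1/2}\le3/2$. (b) $|G'/G|\le Ce^{|t|}$. (c) $-(\ln G)''\ge2$.*

*Proof.* (a) Log-concavity gives $G(t)\ge\varphi(0)^{1/2}\varphi(3t/2)$. Integrate, and use $\int G=\int\varphi$.

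(b) For $t\ge\frac12$, (2) gives $\varphi(t+\frac12)\ge\varphi(t)^{3/2}/8$. Hence $-\ln\varphi\le C(9/4)^{|t|}$, and convexity gives the same kind of bound for the derivative.

(c) Let $\kappa_*=\inf[-(\ln G)'']\ge\frac12$ and $\kappa=\min(\kappa_*,2)$. By symmetry, fix $t\le0$. Let $\langle\cdot\rangle$ denote the mean for the density $\Lambda(s)G(t+s)/\varphi(t)$ on $(-1,1)$, and put

$$r(s)=(\ln G)'(t+s),\qquad l(s)=\frac{\operatorname{sgn}s}{1-|s|},\qquad\rho=\frac{\varphi'(t)}{\varphi(t)}\ge0.$$

Direct integration gives $\langle r\rangle=\langle l\rangle=\rho$, $\langle rl\rangle=\varphi''/\varphi$ and $\mathrm{Cov}(s,l-r)=1$. Write $r=-\kappa s-j(s)$, where $j$ is nondecreasing, and let $\psi=l-\kappa s$. Then

$$-(\ln\varphi)''(t)=-\mathrm{Cov}(r,l)=\kappa-\kappa^2\,\mathrm{Var}(s)+\mathrm{Cov}(j,\psi).\tag{9}$$

The last term equals $-\int j'\Omega$, where $\Omega(\sigma)=\langle(\psi-\langle\psi\rangle)1_{s<\sigma}\rangle$. We claim that $\Omega\le0$.

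The function $\psi$ is odd. On $(0,1)$ it is convex, with $\psi(0+)=1$ and $\psi\ge2\sqrt2-2>\frac45$. It increases beyond $s_*=(1-\kappa^{-1/2})_+<0.3$.

Put $\alpha=V(t-\frac12)/\varphi(t)$, so that $V(t+\frac12)/\varphi(t)=\alpha+\rho$. Since $\varphi=\chi*V$ and $V$ is log-concave, $\alpha(\alpha+\rho)\le1$. Since $s(1-s)\le\frac14$, we also have $\langle s\rangle\le(\alpha+\rho)/4$. Therefore

$$\langle\psi\rangle\ge(\rho-\alpha)/2\ge-\tfrac12.$$

Unless $\frac45<\langle\psi\rangle<1$, the function $\psi-\langle\psi\rangle$ changes sign just once, from negative to positive, and the claim follows.

In the remaining case $\rho<2+\alpha$. Together with $\alpha\rho\le1$, this forces $\rho<\frac52$. Thus $G(t+s)\le G(t)e^{15s/4}$ for $s\ge0$. From $\varphi''\ge-2G$ and (a),

$$\varphi(t-s)\ge\varphi(t)\big(1-\tfrac52s-\tfrac32s^2\big)\ge\varphi(t)(1-3s),\qquad0\le s\le\tfrac13.$$

For $0\le\sigma\le s_*$ it follows that

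$$\frac{\varphi(t)}{G(t)}\,\Omega(\sigma)\le\frac15\int_0^{0.3}e^{15s/4}ds-\frac85\cdot\frac23\int_0^{1/3}(1-3s)^{3/2}ds<0.112-0.142<0.$$

For $\sigma<0$ the claim is immediate. For $\sigma>s_*$ it follows from the monotonicity of $\psi$ and $\Omega(1)=0$.

Now (9) and (B) give $\kappa_*\ge\frac32(\kappa-\kappa^2/6)$. If $\kappa_*<2$, the right side exceeds $\kappa_*$, which is a contradiction. ∎

Next, interlace the forces and velocities by $W_{2i}=G_i$ and $W_{2i+1}=V_i$, and define

$$D_k=\frac{\dot W_{k+1}}{W_{k+1}}-\frac{\dot W_k}{W_k},\qquad h_i=\frac{\sqrt{G_iG_{i+1}}}{V_i},\qquad Q_i=\frac{V_{i-1}V_i}{\varphi_i^2}.$$

**Lemma 3.** *For every $i$ and $t$ there is $\mu_i\in(-1,1)$ such that*

$$D_{2i}\ge1+\mu_i,\qquad D_{2i+1}\ge1-\mu_i,\qquad h_i^2\le0.72(1-\mu_i^2).\tag{10}$$

*Moreover,*

$$Q_i\le0.76,\qquad Q_i\le m_i,\qquad h_i^2\le m_{i+1}.\tag{11}$$

*Proof.* Put $\zeta=t-i$. Let $(1+\mu_i)/2$ be the mean of $s$ for the density $G(\zeta-s)/V_i$ on $[0,1]$. The mean of $(\ln G)'(\zeta-s)$ is $\dot V_i/V_i$, so Lemma 2(c) gives the bounds on $D_k$. It also gives, for some $b$,

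$$G(\zeta-s)\ge\sqrt{G_iG_{i+1}}\;e^{b(s-1/2)}e^{s(1-s)}.$$

Hence $(1\pm\mu_i)/2\ge h_i\int_0^1s\,e^{\pm b(s-1/2)}e^{s(1-s)}ds$. Multiplying these, and applying the Cauchy–Schwarz and Jensen inequalities, we get

$$1-\mu_i^2\ge h_i^2\Big(\int_0^1e^{s(1-s)}ds\Big)^2\ge e^{1/3}h_i^2.$$

This proves (10), since $e^{-1/3}<0.72$.

For the first bound in (11), choose $\tilde G(s)=Ce^{bs-s^2}$ with the same integrals as $G(\zeta+s)$ over $[-1,0]$ and over $[0,1]$. By Lemma 2(c), the set where $G(\zeta+s)\ge\tilde G(s)$ is an interval. It meets both halves, so it contains $0$. As $\Lambda$ decreases in $|s|$, it follows that $\varphi_i\ge\int\Lambda\tilde G$.

By (B), the function $\tilde V=\chi*\tilde G$ satisfies $-(\ln\tilde V)''\ge2-\frac4{12}=\frac53$. Its values at $\pm\frac12$ are $V_{i-1}$ and $V_i$. Jensen's inequality now gives

$$\varphi_i\ge\int_{-1/2}^{1/2}\tilde V\ge e^{5/36}\sqrt{V_{i-1}V_i},$$

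so $Q_i\le e^{-5/18}<0.76$.

The last two bounds follow by integrating, over $s,s'\in[0,1]$, the log-concavity inequalities

$$G(\zeta+s)G(\zeta-s')\le G(\zeta)G(\zeta+s-s'),\qquad G(\zeta)G(\zeta-s-s')\le G(\zeta-s)G(\zeta-s').\qquad∎$$

### 5.2. Linear stability: proof of Theorem 3

#### 5.2.1. Removal of the neutral modes

For a complex solution of (8) in $X$, put $w_{2i}=\sum_{j\ge i}\xi_j$ and $w_{2i+1}=\sum_{j>i}\eta_j$. Then $|w_k|\le Ce^{-k/2}\|y\|$, and

$$\dot w_k=b_k(w_{k-1}-w_{k+1}),\qquad b_{2i}=a_i,\quad b_{2i+1}=1.\tag{12}$$

The translation mode corresponds to the positive solution $w=W$. Let

$$d_k=W_{k+1}w_k-W_kw_{k+1},\qquad A_k=\frac{b_kW_{k+1}}{W_k},\qquad B_k=\frac{b_kW_{k-1}}{W_k}.$$

From (12) we obtain $\dot W_k/W_k=B_k-A_k$ and

$$\dot d_k=J_k-J_{k+1},\qquad J_k=b_k(W_{k+1}w_{k-1}-W_{k-1}w_{k+1})=A_kd_{k-1}+B_kd_k.$$

Thus $\mathcal E(y)=\sum_kd_k=\sum_i(G_i\eta_i+V_i\xi_i)$ is conserved. It is the first variation of the energy, so $\mathcal E(y^T)=0$ and $\mathcal E(y^S)=10H_0\ne0$.

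The sums $S_k=\sum_{j\ge k}d_j$ obey

$$\dot S_k=J_k=A_kS_{k-1}-B_kS_{k+1}+(B_k-A_k)S_k.$$

Consequently $s_k=S_k/\sqrt{W_kW_{k+1}}$ obeys

$$\dot s_k=\Gamma_ks_{k-1}-\frac{B_k}{B_{k+1}}\Gamma_{k+1}s_{k+1}-\frac{D_k}2s_k,\qquad\Gamma_k=\sqrt{A_kB_k}.\tag{13}$$

The coefficients are the quantities bounded in Lemma 3:

$$\Gamma_{2i}=\tfrac32\sqrt{Q_i},\qquad\Gamma_{2i+1}=h_i,\qquad\frac{B_{2i}}{B_{2i+1}}=\frac{3Q_i}{2m_i},\qquad\frac{B_{2i+1}}{B_{2i+2}}=\frac{2h_i^2}{3m_{i+1}}.$$

#### 5.2.2. A Lyapunov functional

Define

$$\mathcal L=\sum_k\omega_k|s_k|^2,\qquad\omega_{2i}=\tfrac23\big(\tfrac{10}3\big)^{2i-2t},\quad\omega_{2i+1}=\big(\tfrac{10}3\big)^{2i+1-2t}.$$

**Lemma 4.** *If this series converges uniformly for $0\le t\le1$, then $\mathcal L(1)\le e^{-1/10}\mathcal L(0)$.*

*Proof.* The off-diagonal coefficients in (13) are bounded. We may therefore apply the following calculation to finite partial sums, integrate in time, and let the edge terms tend to zero.

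With $\hat s_k=\sqrt{\omega_k}\,|s_k|$, equation (13) gives

$$\dot{\mathcal L}\le-\sum_k\big(2\ln\tfrac{10}3+D_k\big)\hat s_k^2+2\sum_k|\Theta_k|\,\hat s_k\hat s_{k+1},\qquad\Theta_k=\Gamma_{k+1}\frac{\omega_{k+1}-\omega_kB_k/B_{k+1}}{\sqrt{\omega_k\omega_{k+1}}}.$$

The ratios $\omega_{k+1}/\omega_k$ are alternately $5$ and $20/9$. By (11) and Lemma 2(a),

$$0\le\Theta_{2i}=\sqrt5\,h_i\Big(1-\frac{3Q_i}{10m_i}\Big)\le\sqrt5\,h_i\Big(1-\frac{Q_i}5\Big),$$

$$0\le\Theta_{2i+1}=\sqrt{5Q_{i+1}}\Big(1-\frac{3h_i^2}{10m_{i+1}}\Big)\le\sqrt{5Q_{i+1}}\Big(1-\frac{h_i^2}5\Big).$$

We split the odd couplings by

$$2\Theta_{2i+1}\hat s_{2i+1}\hat s_{2i+2}\le\sqrt5\,\big[(1-h_i^2/5)^2\hat s_{2i+1}^2+Q_{i+1}\hat s_{2i+2}^2\big].$$

Now use (10) and the elementary bounds

$$\frac{2\ln\frac{10}3-\frac1{10}+1\pm\mu}{\sqrt5}\ge1.477\pm0.447\mu,\qquad\Big(1-\frac{h^2}5\Big)^2\le1-0.37h^2,$$

valid for $|\mu|\le1$ and $h^2\le0.72$. The result is a sum of $2\times2$ forms:

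$$\dot{\mathcal L}+\frac{\mathcal L}{10}\le-\sqrt5\sum_i\Big[U_i\,\hat s_{2i}^2+\tilde U_i\,\hat s_{2i+1}^2-2h_i\Big(1-\frac{Q_i}5\Big)\hat s_{2i}\hat s_{2i+1}\Big],$$

where $U_i=1.477+0.447\mu_i-Q_i>0$ and $\tilde U_i=0.477-0.447\mu_i+0.37h_i^2>0$.

Dropping the index, we must show that $U\tilde U\ge h^2(1-Q/5)^2$. The ratio $(1-Q/5)^2/U$ increases with $Q$, because $2U<5-Q$. We may therefore take $Q=0.76$, for which $U=0.717+0.447\mu$ and $(1-Q/5)^2<0.72$.

The expression $U\tilde U-0.72h^2$ decreases in $h^2$, so we may also take $h^2=0.72(1-\mu^2)$. It then equals, with coefficients rounded to five decimals,

$$(0.01462+0.01180\,\mu)+\mu^2\,(0.12758-0.11908\,\mu).$$

Both brackets exceed $0.002$ on $[-1,1]$. Hence $\dot{\mathcal L}\le-\mathcal L/10$. ∎

#### 5.2.3. Spectrum of $M$

The generator of (8) is $\mathcal A_0+\mathcal K(t)$, where $\mathcal A_0y=(\xi_{i-1}-\xi_i,0)$. We have $\mathcal A_0^2=0$, and $\mathcal K(t)$ is compact because $a_i\to0$ as $|i|\to\infty$. Hence $M$ is a compact perturbation of $\mathsf S(I+\mathcal A_0)$, whose spectral radius is $e^{-1}$. The spectrum in $|z|>e^{-1/20}$ therefore has a finite-dimensional spectral subspace $Y$, which contains $y^T$ and $y^S$. It suffices to prove that $Y_0=Y\cap\ker\mathcal E$ is spanned by $y^T$.

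We first check that Lemma 4 applies to every solution starting in $Y_0$.

*Behind the wave* ($k\to-\infty$), $W_k$ increases with $k$, and $W_{k-2}/W_k\to0$ by Lemma 2(c). Since $\mathcal E=0$,

$$|S_k|=\Big|\sum_{j<k}d_j\Big|\le CW_ke^{-k/2}.$$

Thus $\omega_k|s_k|^2\le C(3e/10)^{|k|}$, which is summable.

*Ahead of the wave*, we continue the solution backward in time. On $Y$ we have $\|M^{-j}\|\le Ce^{j/2}$, so $|\eta_i(t)|+|\xi_i(t)|\le Ce^{-i+t/2}$ for $t\le1$. For $i\ge1$, $m_i(t)$ increases on this time interval. Integrating $\dot w_{2i}=a_i\eta_i$ and then $\dot w_{2i+1}=w_{2i}-w_{2i+2}$ from $-\infty$ gives $|w_{2i}|+|w_{2i+1}|\le Cm_i$.

For large $k$, $W_k$ decreases with $k$. So for $k\in\{2i,2i+1\}$ and $0\le t\le1$,

$$|S_k|\le W_k|w_{k+1}|+CW_{k+1}m_i.$$

Lemma 2(b) gives $G_i/V_i\le\dot V_i/V_i+1\le Ce^i$ and $V_i/\varphi_{i+1}\le\dot\varphi_{i+1}/\varphi_{i+1}+1\le Ce^i$. It follows that $|s_k|^2\le Ce^im_i$. Since $m_i$ has Gaussian decay, the series for $\mathcal L$ converges uniformly.

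Suppose now that $Y_0\ne\mathrm{span}\{y^T\}$. Then some $y\in Y_0$, not a multiple of $y^T$, satisfies $My-zy\in\mathrm{span}\{y^T\}$ with $|z|>e^{-1/20}$. The variables $s_k$ vanish for the translation mode. Hence $s_{k+2}(1)=zs_k(0)$, and $\mathcal L(1)=|z|^2\mathcal L(0)$.

Lemma 4 forces $\mathcal L(0)=0$. Then every $d_k$ vanishes, so $w$ is a multiple of $W$. This contradicts the choice of $y$ and proves Theorem 3. ∎

### 5.3. The loaded chain: proof of Theorems 1 and 2

The vector field in (1) is Lipschitz in $X$ wherever the positive overlaps are bounded. Since $\sqrt{2H}\le\int|f|$, solutions exist for all time.

#### 5.3.1. Initial stage and energy

We work on the maximal time interval on which $H\le H_0+1$, and show that it is all of $\mathbb R$. The function $\Pi\Phi^{1,0}$ solves (1) with the load $G(t-1)$. We claim that, for each $T$,

$$\|x(t)-\Pi\Phi^{1,0}(t)\|\le C_T\,\varepsilon\,e^t,\qquad t\le T.\tag{14}$$

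For a fixed large $T_1$ and small $\varepsilon$, both solutions have so little energy on $t\le-T_1$ that the contact law has Lipschitz constant at most $1/16$. In the equivalent norm with overlaps scaled by $1/4$, their difference grows at a rate of at most $(1+e)/4<1$. The difference is $o(e^t)$ as $t\to-\infty$, so it is bounded by $Ce^t\int e^{-s}|g|\,ds$. Gronwall's inequality on $[-T_1,T]$ completes the proof of (14).

Gronwall's inequality also gives $\|x(t)\|\le Ce^{Lt}$ for $t\ge0$, with a fixed $L$. In the sum $u_1=\sum_{i\ge2}\delta_i$, the terms with $i>Lt+2$ therefore contribute $O(1)$. Hölder's inequality and the energy bound, applied to the other terms, give

$$u_1(t)-u_1(0)\le C(1+t)^{3/5}.$$

The tail $q$ is a superposition of the indicator functions of $[0,s)$, with the positive measure $-dq(s)$. Its work up to any time is thus at most $C\int(1+s)^{3/5}(-dq)\le C\varepsilon$.

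The work of $g$ is at most $C\varepsilon$. By (14), the work of $G(t-1)$ is at most $H_0+C_T\varepsilon+C\int_T^\infty G(s-1)\,ds$. Taking $T$ large and then $\varepsilon$ small, we conclude that the interval is $\mathbb R$ and that

$$\sup_tH\le H_0+o(1)\qquad(\varepsilon\to0).\tag{15}$$

#### 5.3.2. Contraction along the chain

Fix $\gamma<\gamma'<1/20$. By Theorem 3, there is an integer $N$ with $\|M^N|_Z\|\le\frac14e^{-\gamma'N}$. Let $P$ be the projection onto $Y$ along $Z$, and let $\Pi_\ell=\mathsf S^\ell\Pi\mathsf S^{-\ell}$.

As $\ell\to\infty$, $\Pi_\ell\Psi\to\Psi$ in $C^1$ near $(1,0)$. Also $\|P(I-\Pi_\ell)\|\to0$, because $P$ has finite rank. The inverse function theorem then gives, uniformly for large $\ell$, for $c$ near 1 and for small $y$, a decomposition

$$\Pi_\ell\Psi(c,0)+y=\Pi_\ell\Psi(c',\tau')+y',\qquad y'\in Z,\qquad|c'-c|+|\tau'|+\|y'-y\|\le C\|Py\|.\tag{16}$$

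Let $\ell_j=\ell_0+jN$, with $\ell_0$ a large integer, and let $t_0=\ell_0$. We construct recursively

$$\mathsf S^{\ell_j}x(t_j)=\Pi_{\ell_j}\Psi(c_j,\tau_j)+y_j,\qquad y_j\in Z,\qquad t_{j+1}=t_j+\frac{N-\tau_j}{c_j}.$$

By (14) and (16), $\|y_0\|+|c_0-1|+|\tau_0|\le\varepsilon_1$, where $\varepsilon_1=C_{\ell_0}\varepsilon\ge\varepsilon$.

Put $\theta_j=c_jt_j-\ell_j-\tau_j$. The function $\Pi\Phi^{c_j,\theta_j}$ solves (1) with the load $f_j=c_j^6G(c_jt-\theta_j-1)$. On $[t_j,t_{j+1}]$, define

$$y(t)=\mathsf S^{\ell_j}\big(x-\Pi\Phi^{c_j,\theta_j}\big),\qquad\sigma_j=e^{-\ell_j}\int_{t_j}^{t_{j+1}}|f-f_j|\,dt.$$

Gronwall's inequality gives $\|y(t)\|\le C(\|y_j\|+\sigma_j)$. Apart from the boundary forcing, $y$ solves (8) on the half-line, with $a_i(t-t_j)$ replaced by the secant slope $\bar a_i$ of the contact law between the two overlaps.

We claim that $\sup_i|\bar a_i-a_i|=o(1)$. In this subsection, $o(1)$ denotes a quantity that is arbitrarily small when $\ell_0$ is large and $\varepsilon$, $|c_j-1|$, $|\tau_j|$, $\|y_j\|$ and $\sigma_j$ are small.

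Fix a large $\Delta$. At the shifted sites $i\ge-\Delta$, the claim follows from the smallness of $\|y\|$. These sites carry an energy arbitrarily close to $H_0$. By (15), the remaining sites carry arbitrarily little, so both $\bar a_i$ and $a_i$ are small there. This includes open contacts, however wide the gaps.

If $\tilde y$ solves (8) on the whole line, then $\Pi_{\ell_j}\tilde y$ solves the half-line system up to one term, whose coefficient is $a_{1-\ell_j}=o(1)$. Since $t_{j+1}-t_j=N+o(1)$, Duhamel's formula yields

$$\big\|\mathsf S^Ny(t_{j+1})-\Pi_{\ell_{j+1}}M^Ny_j\big\|\le o(1)\|y_j\|+C\sigma_j.$$

We apply (16), use $PM^Ny_j=0$, and obtain

$$\|y_{j+1}\|\le\tfrac12e^{-\gamma'N}\|y_j\|+C\sigma_j,\qquad|c_{j+1}-c_j|+|\tau_{j+1}|\le\|y_j\|+C\sigma_j,\tag{17}$$

with $C$ independent of $\ell_0$.

Let $K=1+2/(1-e^{-\gamma'N})$. We prove by induction that

$$\|y_j\|\le\varepsilon_1e^{-\gamma'Nj},\qquad|c_j-1|+|\tau_j|\le K\varepsilon_1.\tag{18}$$

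If these bounds hold through step $j$, then $|t_j-\ell_j|\le CKj\varepsilon_1$. Since $G$ and $G'$ are bounded and $q\le\varepsilon$,

$$\sigma_j\le CK(j+1)e^{-\ell_0-Nj}\varepsilon_1.$$

Choose $\ell_0$ so large that the term $C\sigma_j$ in (17) is at most $\frac12\varepsilon_1e^{-\gamma'N(j+1)}$, and then choose $\varepsilon_0$ small. Now (17) gives the first bound in (18) at step $j+1$. It also gives

$$|c_{j+1}-c_j|+|\tau_{j+1}|\le2\varepsilon_1e^{-\gamma'Nj},$$

and summation gives the second bound.

Since $\theta_{j+1}-\theta_j=(c_{j+1}-c_j)t_{j+1}-\tau_{j+1}$, the parameters converge to limits $c,\theta$. On $[t_j,t_{j+1}]$ we have $ct=\ell_j+O(1)$ and

$$(1+t)|c_j-c|+|\theta_j-\theta|\le C\varepsilon(j+1)e^{-\gamma'Nj}.$$

Together with (14) and (18), this proves (5).

For Theorem 2, conservation of energy gives (15) directly. The same argument then applies with $\Pi=I$, $\sigma_j=0$ and $\ell_0=0$.

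#### 5.3.3. Peak contact forces

Put $\zeta=ct-\theta-i$ and $\eta_i=\delta_i-c^4\varphi(\zeta)$. By (5) and (14),

$$|\eta_i|\le C\varepsilon e^{\zeta-\gamma ct}\quad(t\ge0),\qquad|\eta_i|\le C\varepsilon\quad(t\le0).\tag{19}$$

For $\zeta\le\Delta$, the overlap is therefore within $O(\varepsilon)$ of $c^4\varphi(\zeta)$. For $\zeta>\Delta$, the energy argument above gives $\delta_i<\varphi(0)/2$, provided that $\Delta$ is large and $\varepsilon$ is small.

Since $\varphi(1)<\varphi(0)$, the maximum of $\delta_i$ over all time is attained where $|\zeta|\le1$. There $|\eta_i|\le C\varepsilon e^{-\gamma i}$. This proves the first inequality in (6), and the second follows from it.

#### 5.3.4. Amplitude of the SW

Let $q=0$ and $\mathcal U(\delta)=\frac25\delta_+^{5/2}$. Write $\bar\delta_i=c^4\varphi(\zeta)$, $\bar f=c^6G(ct-\theta-1)$ and $(\eta,\xi)=x-\Pi\Phi^{c,\theta}$. By convexity, the relative energy

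$$\mathcal R=\sum_{i\ge1}\tfrac12\xi_i^2+\sum_{i\ge2}\big[\mathcal U(\delta_i)-\mathcal U(\bar\delta_i)-\mathcal U'(\bar\delta_i)\eta_i\big]$$

is at least $\frac12\xi_1^2$. It satisfies

$$\dot{\mathcal R}=\xi_1(f-\bar f)+\sum_{i\ge2}\dot{\bar\delta}_i\big[\mathcal U'(\delta_i)-\mathcal U'(\bar\delta_i)-\mathcal U''(\bar\delta_i)\eta_i\big].$$

The last bracket is at most $C\bar\delta_i^{-1/2}\eta_i^2$ in absolute value. By Lemma 2, $|\varphi'|\varphi^{-1/2}$ decays faster than any exponential. Hence (19) shows that the sum has $L^1$ norm $O(\varepsilon^2)$ in time.

Also $\|f-\bar f\|_1\le C\varepsilon$ and $\mathcal R(-\infty)=0$. Thus $\sup\mathcal R\le C\varepsilon\sqrt{\sup\mathcal R}+C\varepsilon^2$, so $0\le\mathcal R\le C\varepsilon^2$.

Finally, $\mathcal R$ differs from $H(x)-H(\Pi\Phi^{c,\theta})$ by a localized linear term, which tends to zero by (5). Letting $t\to\infty$ gives

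$$0\le\mathcal W-c^{10}H_0\le C\varepsilon^2,$$

which is equivalent to (7). ∎

## 6. Summary

We have proved that the log-concave SW of the uncompressed Hertz chain is spectrally and asymptotically stable, and that it forms under all finite duration shocks (3) with small $\varepsilon$. The error in the peak contact force is $O(\varepsilon e^{-\gamma i})$ for every $\gamma<1/20$. The transition regime contains at most $2+\gamma^{-1}\ln_+(C\varepsilon/\beta)$ granules, whatever the duration and momentum of the load. When the tail $q$ is absent, the work of the load fixes the amplitude up to $O(\varepsilon^2)$.

The formation result is local. We have not evaluated $\varepsilon_0$ or $C$, so we do not claim that the cosine and triangular shocks simulated in [9] lie in the class covered, and our results do not contradict those simulations. The rate $1/20$ has not been optimized, and uniqueness of the SW profile is neither used nor proved. Formation from an arbitrary shock remains open.
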